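# The sharp Li–Yau inequality under a nonzero Ricci lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a differential Harnack inequality and an entropy monotonicity formula under $\mathrm{Ric}\ge \pm(n-1)$. They are equalities, at all points and times, for the heat kernels of the sphere and of hyperbolic space. We deduce the exact lower bound for $\partial_t\log u$ at every time, a parabolic analogue of the Bishop–Gromov theorem, and a Li–Yau inequality of classical form with the optimal curvature constant. These results hold on $\mathrm{RCD}$ spaces and are new on manifolds. The sharp inequality is nonlocal in time. We show that this is necessary, which answers a question of Yu and Zhao in the negative.

## 1. Introduction

### Known results

Let $u>0$ solve $\partial_tu=\Delta u$ on a complete $n$-manifold. If $\mathrm{Ric}\ge0$, Li and Yau [LY] proved
$$|\nabla\log u|^2-\partial_t\log u\le \frac n{2t},$$
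and Ni [Ni] proved an entropy monotonicity formula. Both are equalities for the Euclidean heat kernel. They were extended to $\mathrm{RCD}$ spaces in [GM, J] and [JZ, KL], respectively.

Finding the sharp form under a nonzero Ricci bound is a long-standing problem [CLN, Problem 10.5]. For $\mathrm{Ric}\ge-(n-1)$, Davies [D] improved the estimate of [LY] to
$$\beta|\nabla\log u|^2-\partial_t\log u\le \frac{n(n-1)}{4(1-\beta)}+\frac n{2\beta t},\qquad 0<\beta<1. \tag{1}$$
Later estimates of Hamilton, Yau, Bakry–Qian and Li–Xu are contained in that of Bakry, Bolley and Gentil [BBG], the strongest general one known to me. It is always a strict inequality, and as $t\to\infty$ it gives the curvature constant of (1). For $\mathrm{Ric}\ge n-1$ it gives $|\partial_t\log u|=O(e^{-(n-1)t})$, and its authors note that their method cannot reach the correct rate $e^{-nt}$.

Zhang [Z] obtained $\beta=1$ on closed manifolds, with constants depending on the diameter. The entropy formula of Li and Xu [LX] allows negative curvature, but is not an equality on hyperbolic space.

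Yu and Zhao [YZ1, YZ2] replaced $n(n-1)$ by $(n-1)^2$ on manifolds of *constant* curvature $-1$. In [YZ1] they formulated the sharp Li–Yau problem as follows. Does every inequality $\beta|\nabla\log u|^2-\partial_t\log u\le\gamma$ that holds at time $t$ on a space form also hold on all manifolds with the same dimension and Ricci lower bound?

### New results

Throughout,
$$k\in\{1,-1\},\qquad 2\le N<\infty,\qquad \rho=\tfrac{N-1}2,$$
and $(X,d,\mathfrak m)$ is an $\mathrm{RCD}((N-1)k,N)$ space. Examples are complete connected $N$-manifolds with $\mathrm{Ric}\ge(N-1)k$. Other curvature bounds follow by scaling. Let $P_t=e^{t\Delta}$ and $u=P_tf$, where $0\le f\in L^2$ and $f\ne0$.

Let $h_t(r)$ be the heat kernel with pole $0$ of $([0,\pi],\sin^{N-1}r\,dr)$ if $k=1$, and of $([0,\infty),\sinh^{N-1}r\,dr)$ if $k=-1$. For integer $N$ it is the heat kernel of $\mathbb S^N$ or $\mathbb H^N$, up to a constant factor.

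We attach to $f$ the solution of the linear system
$$\partial_tv=\Delta v+2w+(N-2)kv,\qquad \partial_tw=\Delta w-2k\Delta v-Nkw,\qquad (v,w)|_{t=0}=(0,f). \tag{2}$$

**Theorem 1 (sharp Li–Yau inequality and entropy formula).** *For every $t>0$, almost everywhere,*
$$\sqrt{w^2+|\nabla v|^2}\le u\quad(k=1),\qquad\qquad \sqrt{u^2+|\nabla v|^2}\le w\quad(k=-1).$$
*The deficit $\delta_t=k\big(u-\sqrt{w^2+k|\nabla v|^2}\big)\ge0$ satisfies $\delta_t\ge P_{t-s}\delta_s$ for $s<t$. Hence $\mathcal E(t)=\int\delta_t\,d\mathfrak m\in[0,\infty]$ is nondecreasing. For the heat kernels of $\mathbb S^N$ and $\mathbb H^N$, the deficit vanishes identically.*

If $k$ is treated as a parameter and tends to $0$, then formally
$$\delta_t\to2t^2\Big(\partial_tu+\frac{Nu}{2t}-\frac{|\nabla u|^2}u\Big),\qquad \mathcal E'\to-2t\,\mathcal W',$$
where $\mathcal W$ is Ni's entropy. So Theorem 1 is the curved form of both classical results.

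In negative curvature the inequality can be written in terms of $u$ alone. For $j\ge1$ put
$$A_ju(x,t)=u(x,t)-\int_0^\infty\pi^2j^2e^{-\pi^2j^2\tau}\sqrt{s/t}\;e^{-\rho^2(t-s)}u(x,s)\,d\tau,\qquad s=\frac t{1+4t\tau},$$
and
$$D_-u=\rho u+\frac2t\sum_{j\text{ odd}}A_ju,\qquad D_+u=\Big(\rho+\frac1t\Big)u+\frac2t\sum_{j\text{ even}}A_ju .$$
These operators involve only the values $u(x,s)$, $s\le t$, at the same point $x$.

**Theorem 2.** *If $k=-1$, then $D_\pm u\ge0$ and, almost everywhere,*
$$|\nabla u|^2\le D_-u\cdot D_+u .$$
*Equality holds at all points and times for the heat kernel of $\mathbb H^N$.*

The next two consequences are local.

**Theorem 3 (parabolic Bishop–Gromov theorem).** *For $k=\pm1$, every $x\in X$ and every $t>0$,*
$$\partial_t\log u(x,t)\ge\partial_t\log h_t(0).$$
*If $k=1$, then also $\partial_t\log u(x,t)\le\partial_t\log h_t(\pi)$.*

Both bounds are attained by the model heat kernel at every time. Here are three special cases.

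* On a 3-manifold with $\mathrm{Ric}\ge-2$, one has $\partial_t\log u\ge-\frac3{2t}-1$.
* For $k=1$, the bounds are asymptotic to $\mp N(N+1)e^{-Nt}$.
* If $\mathrm{Ric}_{M^n}\ge n-1$, then $\mathrm{Tr}\,e^{t\Delta_M}/\mathrm{Tr}\,e^{t\Delta_{\mathbb S^n}}$ is nondecreasing in $t$, from $\mathrm{vol}\,M/\mathrm{vol}\,\mathbb S^n$ to $1$. This contains Bishop's volume bound and the heat trace inequality of Bérard and Gallot.

**Theorem 4 (optimal curvature constant).** *If $k=-1$, there is $C_N$ depending only on $N$ such that, almost everywhere,*
$$|\nabla\log u|\le\rho+\sqrt{\partial_t\log u+\rho^2+C_N/t}.$$
*Consequently, for all $0\le\beta<1$,*
$$\beta|\nabla\log u|^2-\partial_t\log u\le\frac{(N-1)^2}{4(1-\beta)}+\frac{C_N}t .$$

The first constant on the right is optimal. It is attained in the half-space model of $\mathbb H^N$ by $u=x_N^pe^{p(p-2\rho)t}$ with $p=\rho/(1-\beta)$.

On complete manifolds, Theorems 2–4 hold for every positive solution on $M\times(0,T)$. Indeed, uniqueness for nonnegative solutions [LY] gives $u(t+\varepsilon)=P_tu(\varepsilon)$. So $u$ is a $C^\infty_{\rm loc}$ limit of solutions $u_i$ with $L^2$ data, and Fatou's lemma gives $\limsup D_\pm u_i\le D_\pm u$.

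By Theorem 3, the question of Yu and Zhao has a positive answer for $\beta=0$. For $\beta>0$ the answer is negative. Let $\gamma(\beta,t)$ be the best constant in $\beta|\nabla\log u|^2-\partial_t\log u\le\gamma$ on $\mathbb H^3$ at time $t$.

**Theorem 5.** *For every $\beta\in(0,1)$ and every sufficiently large $t$, there is a complete smooth metric on $\mathbb R^3$ with sectional curvature $\ge-1$ whose heat kernel satisfies*
$$\beta|\nabla\log u|^2-\partial_t\log u>\gamma(\beta,t)$$
*somewhere at time $t$.*

It follows that no inequality $\partial_t\log u\ge\Psi(t,|\nabla\log u|)$ can hold on all complete 3-manifolds with $\mathrm{Ric}\ge-2$ and be an equality for the heat kernel of $\mathbb H^3$. Since $|\nabla\log h_t|$ takes all values $a\ge0$, such a $\Psi$ would satisfy $\Psi(t,a)\ge\beta a^2-\gamma(\beta,t)$, contradicting Theorem 5. In this sense the nonlocality in Theorem 2 is necessary. I do not determine the optimal $C_N$ in Theorem 4.

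## 2. Proof of Theorem 1

We use the calculus on $\mathrm{RCD}$ spaces from [S, G]. A *test function* is a bounded Lipschitz $v\in D(\Delta)$ with $\Delta v\in W^{1,2}$. Its Hessian $H$ satisfies $\nabla|\nabla v|^2=2H\nabla v$ and $\|H\|_2^2\le\|\Delta v\|_2^2+(N-1)\|\nabla v\|_2^2$.

Han's Bochner inequality [H, Theorem 3.3] states that, in the sense of measures,
$$\tfrac12\Delta|\nabla v|^2\ge\langle\nabla v,\nabla\Delta v\rangle+(N-1)k|\nabla v|^2+|H|^2+\frac{(\Delta v-\operatorname{tr}H)^2}{N-n}.$$
Here $n\le N$ is the local dimension. Where $n=N$, one has $\operatorname{tr}H=\Delta v$ and the last term is omitted. Completing the square gives, for every bounded function $c$,
$$\tfrac12\Delta|\nabla v|^2\ge\langle\nabla v,\nabla\Delta v\rangle+(N-1)k|\nabla v|^2+|H+c\,\mathrm{Id}|^2-2c\Delta v-Nc^2. \tag{3}$$

**Lemma 1.** *Let $a,v\in D(\Delta)$ with $\Delta v\in W^{1,2}$. For $\varepsilon>0$ let $R=\sqrt{\varepsilon^2+a^2+|\nabla v|^2}$. Then $R-\varepsilon\in W^{1,2}$, and in the weak sense*
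$$\Delta R\ge \frac{a(\Delta a-2\Delta v-Na)+\langle\nabla v,\nabla(\Delta v+2a+(N-2)v)\rangle}R\qquad(k=1),$$
$$\Delta R\ge \frac{a\Delta a+\langle\nabla v,\nabla(\Delta v+2R-(N-2)v)\rangle}R-2\Delta v-NR\qquad(k=-1).$$

*Proof.* Suppose first that $a,v$ are test functions. Then
$$R\Delta R=a\Delta a+|\nabla a|^2+\tfrac12\Delta|\nabla v|^2-|\nabla R|^2.$$

If $k=1$, take $c=a$ in (3). Since $R\nabla R=a(\nabla a-\nabla v)+(H+a\,\mathrm{Id})\nabla v$, Cauchy–Schwarz gives
$$|\nabla R|^2\le|\nabla a-\nabla v|^2+|H+a\,\mathrm{Id}|^2.$$

If $k=-1$, take $c=R$. Since $R(\nabla R+\nabla v)=a\nabla a+(H+R\,\mathrm{Id})\nabla v$, we have
$$|\nabla R+\nabla v|^2\le|\nabla a|^2+|H+R\,\mathrm{Id}|^2.$$
Substitution gives the two inequalities.

In general, choose test functions with $a_i\to a$ in $D(\Delta)$ and $(v_i,\Delta v_i)\to(v,\Delta v)$ in $W^{1,2}$. Functions $P_\eta g$ with $\eta>0$ and $g\in L^2\cap L^\infty$ suffice. Since $|\nabla R_i|\le|\nabla a_i|+|H_i|$, the functions $R_i-\varepsilon$ converge strongly in $L^2$ and weakly in $W^{1,2}$. The quotients $a_i/R_i$ and $\nabla v_i/R_i$ are bounded by $1$ and converge in $L^2$. So the inequalities pass to the limit. ∎

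Put $\kappa^2=-\Delta+k\rho^2$. Define entire functions of the operator $\kappa^2$ by
$$(\mathsf C(y),\mathsf S(y))=\Big(\cosh y\kappa,\frac{\sinh y\kappa}\kappa\Big)\ \ (k=1),\qquad (\mathsf C(y),\mathsf S(y))=\Big(\cos y\kappa,\frac{\sin y\kappa}\kappa\Big)\ \ (k=-1).$$
Since $\mathsf S'=\mathsf C$ and $\mathsf C'=k\kappa^2\mathsf S$, the unique $L^2$ solution of (2) is
$$v=e^{-kt}\,\mathsf S(2t)P_tf,\qquad w=e^{-kt}\big(\mathsf C(2t)-k\rho\,\mathsf S(2t)\big)P_tf. \tag{4}$$
For $t>0$ it is smooth with values in the domain of every power of $\Delta$. As $t\to0$, it tends to $(0,f)$ in $W^{1,2}\times L^2$.

Write $Q=\sqrt{w^2+k|\nabla v|^2}$ and fix $s\ge0$.

**The case $k=1$.** Apply Lemma 1 with $a=w$. By (2), its right side is $\partial_tR$. Thus $F=R-\varepsilon-P_{t-s}Q_s$ satisfies $(\partial_t-\Delta)F\le0$, and $F\le0$ at time $s$.

**The case $k=-1$.** Suppose $z\in L^2$ satisfies $\sqrt{z^2+|\nabla v_s|^2}\le w_s$. Apply Lemma 1 with $a=P_{t-s}z$. By (2),
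$$(\partial_t-\Delta)(R-w)\le-\frac2R\langle\nabla v,\nabla(R-w)\rangle+N(R-w).$$
Thus $F=e^{-N(t-s)}(R-w)-\varepsilon$ satisfies $(\partial_t-\Delta)F\le2|\nabla F|$, and $F\le0$ at time $s$.

In both cases $F_+\in W^{1,2}$. Testing with $F_+$ gives
$$\frac12\frac d{dt}\int F_+^2\le-\int|\nabla F_+|^2+2\int F_+|\nabla F_+|\le\int F_+^2.$$
Hence $F\le0$ for all $t\ge s$. Now let $\varepsilon\to0$.

For $k=1$ we get $Q_t\le P_{t-s}Q_s$, and $s=0$ gives $Q\le u$. For $k=-1$, the choice $s=0$, $z=f$ gives the stated inequality. In particular $Q$ is well defined, and the choice $z=Q_s$ gives $Q_t\ge P_{t-s}Q_s$. In both cases $\delta_t\ge P_{t-s}\delta_s$. Since $P_t$ preserves mass, $\mathcal E$ is nondecreasing.

**Equality.** On the space forms, differentiation shows that the solution of (2) with $f$ a Dirac mass is given by
$$(w,\partial_rv)=(h_t\cos r,-h_t\sin r)\quad\text{or}\quad(w,\partial_rv)=(h_t\cosh r,-h_t\sinh r). \tag{5}$$
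The additive function of time in $v$ is fixed by the first equation of (2). Hence $Q=h_t$. ∎

## 3. Proof of Theorem 2

Let $k=-1$. We express functions of the Laplacian through the wave propagator, as in [CGT]. For an even function $\varphi$ with Gaussian decay, set
$$\mathcal T[\varphi]=\int_{\mathbb R}\varphi(\xi)\cos(\xi\kappa)f\,d\xi,\qquad I\varphi(\xi)=\int_{|\xi|}^\infty\varphi(\eta)\sinh\eta\,d\eta .$$
The first integral converges because $\|\cos\xi\kappa\|\le\cosh\rho\xi$. Integration by parts gives
$$\mathcal T[I\varphi]=\int_{\mathbb R}\varphi(\xi)\sinh\xi\;\mathsf S(\xi)f\,d\xi .$$

Let $G_s(\xi)=(4\pi s)^{-1/2}e^{-\xi^2/4s}$, so that $\int G_se^{z\xi}d\xi=e^{sz^2}$. Then (4) becomes
$$e^{\rho^2s}(u,v,w)(s)=\big(\mathcal T[G_s],\ \mathcal T[IG_s],\ \mathcal T[G_s\cosh\xi+\rho IG_s]\big).$$
So Theorem 1 says that, for $\varphi=G_s$,
$$\sqrt{\mathcal T[\varphi]^2+|\nabla\mathcal T[I\varphi]|^2}\le\mathcal T[\varphi\cosh\xi+\rho I\varphi]. \tag{6}$$
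By the triangle inequality, (6) also holds when $\varphi$ is an integral of the $G_s$, $0<s\le t$, against a finite positive measure. The integrals converge because $u,v,\nabla v,w$ are bounded in $L^2$ on $(0,t]$.

For $c>0$, the function
$$\frac{c\xi}{\sinh c\xi}=\prod_{j\ge1}\Big(1+\frac{c^2\xi^2}{\pi^2j^2}\Big)^{-1}$$
is the Laplace transform, evaluated at $\xi^2$, of a sum of independent exponential random variables. Moreover,
$$e^{-\tau\xi^2}G_t=\sqrt{s/t}\;G_s,\qquad s=t/(1+4t\tau). \tag{7}$$
Therefore **(6) holds for $\varphi=\xi G_t/\sinh c\xi$, for every $c>0$.**

Take $\varphi=\xi G_t/(2t\sinh\xi)$, for which $I\varphi=G_t$. Then (6) gives
$$|\nabla\mathcal T[G_t]|^2\le\mathcal T\Big[\Big(\rho+\frac\xi{2t}\tanh\frac\xi2\Big)G_t\Big]\cdot\mathcal T\Big[\Big(\rho+\frac\xi{2t}\coth\frac\xi2\Big)G_t\Big],$$
and both factors are nonnegative. We have the partial fraction expansions
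$$\xi\tanh\frac\xi2=\sum_{j\text{ odd}}\frac{4\xi^2}{\xi^2+\pi^2j^2},\qquad \xi\coth\frac\xi2=2+\sum_{j\text{ even}}\frac{4\xi^2}{\xi^2+\pi^2j^2}\qquad(j\ge1). \tag{8}$$
By (7), $\mathcal T\big[\frac{\xi^2}{\xi^2+\pi^2j^2}G_t\big]=e^{\rho^2t}A_ju$. So the two factors are $e^{\rho^2t}D_-u$ and $e^{\rho^2t}D_+u$, which proves the inequality.

For the heat kernel of $\mathbb H^N$, (5) shows that $(u,\partial_rv,w)(s)$ is a positive multiple of $(1,-\sinh r,\cosh r)$ for every $s$. Hence equality in (6) survives integration in $s$. ∎

## 4. Proof of Theorem 3

We reduce the theorem to a one-dimensional heat equation on the wedge $0\le y\le t$.

The heat kernel $p_t(x,\cdot)$ of $X$ is positive and depends continuously on $x$ in $L^2$. Fix $x$, and let $E_\lambda$ be the spectral resolution of $-\Delta$. The signed measure $d\mu=e^{\eta\lambda}\,d\langle E_\lambda f,p_\eta(x,\cdot)\rangle$ does not depend on $\eta>0$, and $\int e^{-\eta\lambda}d|\mu|<\infty$ for all $\eta>0$.

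If $g$ decays exponentially, then $g(-\Delta)f$ is continuous and $g(-\Delta)f(x)=\int g\,d\mu$. We may therefore evaluate our scalar inequalities at $x$. Define
$$U(t)=e^{-k\rho^2t}u(x,t),\qquad V(y,t)=\big(\mathsf S(y)e^{-t\kappa^2}f\big)(x).$$
The function $V$ is smooth and odd in $y$, and
$$V_t=-kV_{yy},\qquad V_y(0,t)=U(t)>0 .$$

### 4.1. Boundary inequalities

**Lemma 2.** *On the line $y=t$,*
$$V_t+(\rho+\tfrac12)V_y-\tfrac{k\rho}2V\ge0. \tag{9}$$
*If $k=1$, then on the same line*
$$V_y-\rho V\ge0. \tag{10}$$

*Proof for $k=-1$.* Take $\varphi=\xi G_t/(2\sinh\frac\xi2)$ in (6). This gives $\mathcal T[(\cosh\xi-1)\varphi+\rho I\varphi]\ge0$. We have
$$(\cosh\xi-1)\varphi=\xi\sinh(\xi/2)\,G_t,\qquad \varphi\sinh\xi=\xi\cosh(\xi/2)\,G_t.$$
Put $z=\frac12+i\kappa$ and use $\int\xi e^{z\xi}G_t\,d\xi=2tze^{tz^2}$. For real $\kappa$, the multiplier applied to $f$ is
$$\frac{2t}\kappa\operatorname{Im}\big[(\rho+i\kappa)ze^{tz^2}\big]=2te^{t/4}e^{-t\kappa^2}\Big[(\rho+\tfrac12)\cos t\kappa+(\tfrac\rho2-\kappa^2)\frac{\sin t\kappa}\kappa\Big]. \tag{11}$$
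By analyticity, the right side is the multiplier on the whole spectrum. This proves (9).

*Proof for $k=1$.* The spectrum is discrete. By the Lichnerowicz bound $\lambda_1\ge N$ [EKS], every spectral value satisfies $\kappa=\rho$ or $\kappa\ge\rho+1$.

Theorem 1 gives $u\mp w\ge0$. By (4), the multiplier of $e^{-\rho^2s}(u\mp w)(s)$ is
$$\frac{(\kappa+\rho)\big(Z(\kappa)\mp Z(\kappa+1)\big)+(\kappa-\rho)\big(Z(\kappa)\mp Z(\kappa-1)\big)}{2\kappa}, \tag{12}$$
where $Z(\kappa)=e^{-s\kappa^2}$. On the spectrum, this involves only values of $Z$ on $[\rho,\infty)$. So (12) preserves positivity whenever $Z$ is, on that interval, a positive mixture of the functions $e^{-s\kappa^2}$ with $s\ge t$.

We claim that the following are such mixtures, where $a$ runs over $\frac12,\frac32,\dots$:
$$Z_1(\kappa)=\sum_a(\kappa+a)e^{-t(\kappa+a)^2},\qquad Z_2(\kappa)=\sum_a(-1)^{a-1/2}e^{-t(\kappa+a)^2}.$$
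Use the subordination formula
$$e^{-b\kappa}=\int_0^\infty\frac{b\,e^{-b^2/4\tau}}{2\sqrt\pi\,\tau^{3/2}}\,e^{-\tau\kappa^2}d\tau$$
and its derivative in $b$, at $b=2ta$. With $A=t+t^2/\tau$, this gives $Z_i=\int_0^\infty e^{-(t+\tau)\kappa^2}m_i(\tau)\,d\tau$, where
$$m_1=\frac1{2\sqrt\pi\,\tau^{3/2}}\sum_a(2Aa^2-1)e^{-Aa^2},\qquad m_2=\frac t{\sqrt\pi\,\tau^{3/2}}\sum_a(-1)^{a-1/2}a\,e^{-Aa^2}.$$
Sums and integrals can be interchanged because $A\ge t$.

By Jacobi's identity, the sum in $m_2$ equals $\frac12e^{-A/4}\prod_{j\ge1}(1-e^{-2jA})^3>0$. The sum in $m_1$ equals $-2\sqrt A\,\frac d{dA}\big(\sqrt A\sum_ae^{-Aa^2}\big)$. Poisson summation and the theta product formula give
$$\sqrt A\sum_ae^{-Aa^2}=\frac{\sqrt\pi}2\prod_{j\ge1}\frac{1-q^j}{1+q^j},\qquad q=e^{-\pi^2/A}.$$
This decreases in $A$, so $m_1\ge0$. The claim follows.

Now
$$Z_1(\kappa)-Z_1(\kappa+1)=(\kappa+\tfrac12)e^{-t(\kappa+1/2)^2},\qquad Z_2(\kappa)+Z_2(\kappa+1)=e^{-t(\kappa+1/2)^2}.$$
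Insert $Z_1$ in (12) with the upper sign, and $Z_2$ with the lower sign. The results are $e^{-t/4}e^{-t\kappa^2}$ times, respectively,
$$(\rho+\tfrac12)\mathsf C(t)-(\kappa^2+\tfrac\rho2)\mathsf S(t)\qquad\text{and}\qquad \mathsf C(t)-\rho\,\mathsf S(t).$$
These give (9) and (10). ∎

### 4.2. Negative curvature

**The model function.** The inversion formula for the Jacobi transform [K] gives $e^{\rho^2t}h_t(0)=c_NU^0(t)$, where
$$U^0(t)=\int_0^\infty e^{-t\kappa^2}\Pi(\kappa)\,d\kappa,\qquad \Pi(\kappa)=|\Gamma(\rho+i\kappa)|^2\,\kappa\sinh\pi\kappa .$$
The density $\Pi$ is a constant multiple of $\kappa^2\prod_{j\ge0}\frac{1+\kappa^2/(j+1)^2}{1+\kappa^2/(j+\rho)^2}$. Taking the logarithmic derivative and telescoping gives $\kappa\Pi'/\Pi\le2+2\lceil\rho-1\rceil\le N+1$. Integration by parts then yields
$$0<-t\,\frac{(U^0)'}{U^0}\le\frac{N+2}2\le N. \tag{13}$$

Let
$$V^0(y,t)=\int_0^\infty\frac{\sin y\kappa}\kappa\,e^{-t\kappa^2}\Pi(\kappa)\,d\kappa.$$
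Then $V^0$ *satisfies (9) with equality*. Indeed, by (11), the left side of (9) is a multiple of
$$\int_{\operatorname{Re}z=1/2}z\,e^{tz^2}\,\Gamma(\rho+\tfrac12+z)\,\Gamma(\rho+\tfrac12-z)\cos\pi z\,dz .$$
The integrand is odd, and it is holomorphic with Gaussian decay in $|\operatorname{Re}z|\le\frac12$. Shifting to $\operatorname{Re}z=0$ shows that the integral vanishes.

Next, $V^0>0$ for $0<y\le t$. By (13), $|V^0/(yU^0)-1|\le Nt/6$ there, so this holds for small $t$. Suppose $V^0/y$ first vanishes at time $t_0$. Since $U^0>0$, the strong maximum principle shows that the zero is at $y=t_0$. By Hopf's lemma, $V^0_y<0$ there. Equality in (9) reads
$$\frac d{dt}V^0(t,t)=-(\rho-\tfrac12)V_y^0(t,t)-\tfrac\rho2V^0(t,t).$$
If $\rho>\frac12$, the right side is positive at $t_0$, which is impossible at a first zero. If $\rho=\frac12$, then $V^0(t,t)=ce^{-t/4}$ never vanishes.

**Comparison.** We may replace $f$ by $P_\eta f$ and let $\eta\to0$ at the end. Then $\mu$ is finite, so $|V|\le Cy$ for $0\le y\le t\le1$.

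The ratio $\Phi=V/V^0$ is smooth and even in $y$ on $|y|\le t$. It tends to $0$ uniformly as $t\to0$, because $U^0(t)\to\infty$. It satisfies
$$\Phi_t=\Phi_{yy}+2\frac{V^0_y}{V^0}\Phi_y\quad(y\neq0),\qquad \Phi_t=3\Phi_{yy}\quad(y=0),$$
$$\Phi_t+(\rho+\tfrac12)\Phi_y\ge0\quad(y=t).$$

We show that $\Phi$ is nondecreasing in $y\in[0,t]$, using a two-point maximum principle in the style of Kruzhkov and Andrews–Clutterbuck. If it is not, then for some $\varepsilon,t_1>0$ the function
$$\Phi(y_1,t)-\Phi(y_2,t)-\varepsilon t$$
has a positive maximum on $\{0\le y_1\le y_2\le t\le t_1\}$. At the maximum, $t>0$ and $y_1<y_2$. The point $y_1$ is a local maximum of the even function $\Phi(\cdot,t)$, so $\Phi_t(y_1,t)\le0$. There are two cases.

* If $y_2<t$, then $y_2$ is a local minimum, so $\Phi_t(y_2,t)\ge0$.
* If $y_2=t$, then $\Phi_y(t,t)\le0$, so $\frac d{dt}\Phi(t,t)\ge-(\rho-\frac12)\Phi_y(t,t)\ge0$.

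Decrease $t$ slightly, keeping $y_2=t$ in the second case. This strictly increases the function, a contradiction.

Hence $\Phi_t(0,t)=3\Phi_{yy}(0,t)\ge0$. Since $\Phi(0,t)=c_Nu(x,t)/h_t(0)$, the theorem follows for $k=-1$.

### 4.3. Positive curvature

Now $V$ solves the backward heat equation, and we argue from $t=\infty$.

**The model functions.** Let $V^0$ and $V^\pi$ be the functions $V$ of the model interval at $x=0$ and $x=\pi$, with $f$ the Dirac mass at $0$. Lemma 2 applies to them by approximation.

The Gegenbauer eigenfunctions, normalized by $\phi_j(0)=1$, have $\kappa=j+\rho$ and satisfy
$$2\kappa\cos r\;\phi_j=(\kappa+\rho)\phi_{j+1}+(\kappa-\rho)\phi_{j-1}.$$
Comparison with (12) shows that $w=h_t\cos r$, for every real $N$. So $u-w=0$ at $r=0$, and $u+w=0$ at $r=\pi$. The proof of Lemma 2 therefore gives equality in (9) for $V^0$ and equality in (10) for $V^\pi$.

**Large-time behaviour and positivity.** Each of $V,V^0,V^\pi$ has the form
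$$c\,e^{-\rho^2t}\sinh(\rho y)\,\big(1+E(y,t)\big),\qquad c>0, \tag{14}$$
where $E,E_y,E_{yy}=O(e^{-\rho t})$ as $t\to\infty$, uniformly for $|y|\le t$. Indeed, a spectral value $\kappa\ge\rho+1$ contributes to these three quantities at most its $|\mu|$-weight times
$$C(1+t)\kappa^2e^{-t(\kappa-\rho)(\kappa+\rho-1)},$$
and $(\kappa-\rho)(\kappa+\rho-1)\ge2\rho$.

Each of the three functions is positive for $0<y\le t$. For large $t$ this follows from (14). For earlier times, consider $e^{-(\rho+1)y+At}V$ with $A>(\rho+1)^2$ on a compact time interval. The equation excludes a negative minimum with $0<y<t$, and (10) excludes one with $y=t$. So $V\ge0$. Strict positivity follows from the strong maximum principle, Hopf's lemma and (10).

**Comparison.** Let $\bar V$ be $V^0$ or $V^\pi$, and put $\Phi=V/\bar V$ and $b=\bar V_y/\bar V$. Put $\Psi=-\Phi_y$ if $\bar V=V^0$, and $\Psi=\Phi_y$ if $\bar V=V^\pi$. Then
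$$-\Phi_t=\Phi_{yy}+2b\Phi_y,\qquad -\Psi_t=\Psi_{yy}+2b\Psi_y+2b_y\Psi,\qquad\Psi(0,t)=0 .$$
On $y=t$, Lemma 2 and the model equalities give
$$\Psi_y+(2b-\rho-\tfrac12)\Psi\ge0\quad(\bar V=V^0),\qquad\qquad\Psi\ge0\quad(\bar V=V^\pi).$$
By (10) for $V^0$, the coefficient satisfies $2b-\rho-\frac12\ge\rho-\frac12\ge0$.

Fix $t_1>0$. By (14) and positivity, $b_y\le Ce^{-\rho t}$ for $t\ge t_1$, and $\Psi\to0$ uniformly as $t\to\infty$. Thus $\Psi\exp(-2Ce^{-\rho t}/\rho)$ solves a backward parabolic equation with nonpositive zeroth-order coefficient.

If this function were negative somewhere in $t\ge t_1$, it would attain a negative minimum. Take the latest time at which it does so. The strong maximum principle excludes $0<y<t$. The boundary condition, together with Hopf's lemma, excludes $y=t$. Hence $\Psi\ge0$.

Finally, $\Phi_t(0,t)=-3\Phi_{yy}(0,t)$. This is nonnegative for $\bar V=V^0$ and nonpositive for $\bar V=V^\pi$. So $u(x,t)/h_t(0)$ is nondecreasing and $u(x,t)/h_t(\pi)$ is nonincreasing. ∎

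## 5. Proof of Theorem 4

Fix $x$ and let $U(t)=e^{\rho^2t}u(x,t)$. By Theorem 3 and (13),
$$Y(t):=t\,U'(t)/U(t)+N+1\ge1 .$$
We first show that $Y$ cannot drop quickly. This controls the past of $u$ by its present time derivative.

**Step 1: $tY'\ge-C_1Y$, with $C_1=C_1(N)$.**

Let $L=\Delta+\rho^2$. By Theorem 3 and (13), the operator $(L+N/\tau)e^{\tau L}$ preserves positivity for every $\tau>0$. Fix $t$, and set
$$m=\lceil Y(t)\rceil+2,\qquad \tau=\frac t{2m},\qquad c=\frac N\tau.$$
For $0\le i\le m$ and $s\ge t/2$, the operator
$$(L+c)^ie^{sL}=\big[(L+c)e^{\tau L}\big]^ie^{(s-i\tau)L}$$
preserves positivity. So $W(s)=e^{cs}U(s)$ has nonnegative derivatives up to order $m$ on $[t/2,t]$.

As in Williamson's theory of multiply monotone functions, Taylor's formula now writes $W$ as a positive mixture of the functions $(s-t/2)^i$, $i<m$, and $(s-s')_+^{m-1}$, $t/2<s'<t$. At $s=t$, each of these functions $E$ satisfies
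$$E''\ge\Big(1-\frac1{m-1}\Big)\frac{(E')^2}E-\frac2tE'.$$
By Cauchy–Schwarz, so does $W$. Put $\Lambda=tW'(t)/W(t)$, so that $0\le\Lambda\le Y+2Nm\le9NY$. Then
$$t^2(\log U)''=t^2(\log W)''\ge-\frac{\Lambda^2}{m-1}-2\Lambda\ge-(81N^2+18N)Y .$$
Since $tY'=Y-N-1+t^2(\log U)''$, Step 1 follows.

**Step 2: estimating $A_ju$.**

Fix $t$ and write $Y=Y(t)$. For $\sigma\ge0$, let $s=t/(1+\sigma)$ and $q(\sigma)=\sqrt{s/t}\;U(s)/U(t)$. By Step 1,
$$-(\log q)'(\sigma)\le \frac{Y(s)}{1+\sigma}\le Y\,(1+\sigma)^{C_1-1}.$$
Hence $q\ge\exp(-Y(\sigma+B\sigma^2))$ on $[0,1]$, for some $B=B(N)\ge1$. Put $Y_1=Y+4B$ and $Y_2=Y+8B$. Then
$$1-q(\sigma)\le1-e^{-Y_1\sigma}+BY_1\sigma^2e^{-Y_1\sigma}.$$
This also holds for $\sigma\ge1$, where the right side is at least $1$. With $\alpha=\pi^2j^2/4t$, we obtain
$$\frac{A_ju}u=\int_0^\infty\alpha e^{-\alpha\sigma}(1-q)\,d\sigma\le\frac{Y_1}{Y_1+\alpha}+\frac{2BY_1\alpha}{(Y_1+\alpha)^3}\le\frac{Y_2}{Y_2+\alpha}.$$
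The last step uses $Y_2+\alpha\le2(Y_1+\alpha)$.

**Step 3: conclusion.**

Let $\xi=2\sqrt{tY_2}$, so that $A_ju/u\le\xi^2/(\xi^2+\pi^2j^2)$. Theorem 2, (8) and the bound $\xi\coth\xi\le1+\xi$ give
$$|\nabla\log u|^2\le\Big(\rho+\frac\xi{2t}\tanh\frac\xi2\Big)\Big(\rho+\frac\xi{2t}\coth\frac\xi2\Big)=\rho^2+\frac{\xi^2}{4t^2}+\frac\rho t\,\xi\coth\xi\le\Big(\rho+\sqrt{\frac{\xi^2}{4t^2}+\frac\rho t}\Big)^2 .$$
This is the first assertion, with $C_N=N+1+8B+\rho$. The second follows from $\beta(\rho+a)^2\le a^2+\beta\rho^2/(1-\beta)$. ∎

## 6. Proof of Theorem 5

The example is a smoothed hyperbolic cone. Diffraction at the cone axis contributes a negative term to the heat kernel, and this term breaks the inequality.

**Step 1: the constant on $\mathbb H^3$.** The heat kernel is $h_t(d)=(4\pi t)^{-3/2}\frac d{\sinh d}e^{-t-d^2/4t}$. Put
$$a(d)=-\partial_d\log h_t=\frac d{2t}+\coth d-\frac1d,\qquad b(d)=\partial_t\log h_t=\frac{d^2}{4t^2}-\frac3{2t}-1 .$$
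Note that $a'\ge1/2t$. A Li–Yau inequality holds for all positive solutions if and only if it holds for the heat kernel [YZ1, Theorem 1.1]. Hence $\gamma=\gamma(\beta,t)=\max_{d\ge0}(\beta a^2-b)$.

Let $d_0$ be a maximizer and $a_0=a(d_0)$. The function $\coth d-1/d$ increases from $0$ to $1$, and $\beta(\zeta+1)^2-\zeta^2$ has its unique maximum at $\zeta=\beta/(1-\beta)$. Therefore
$$\frac{d_0}{2t}\to\frac\beta{1-\beta}>0\qquad(t\to\infty). \tag{15}$$

**Step 2: a solution on a cone.** Consider the metric
$$dz^2+\cosh^2z\,(dr^2+\sinh^2r\,d\theta^2),\qquad\theta\in\mathbb R/\alpha\mathbb Z,\qquad\alpha=\frac{4\pi}3 .$$
It is hyperbolic for $r>0$. Let $o$ be the point $(z,r,\theta)=(0,1,0)$. Define $K(\omega)=h_t(d(\omega))$, where
$$\cosh d(\omega)=\cosh z\,(\cosh r\cosh1-\sinh r\sinh1\cos\omega).$$
As a function of $\cosh d$, the kernel $h_t$ is holomorphic off $(-\infty,-1]$. So $K$ satisfies the heat equation, with $\omega$ in place of $\theta$, also for complex $\omega$.

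Following Sommerfeld's classical construction, set
$$p=\frac1\alpha\operatorname{Re}\int_{\mathcal C}K(\omega)\;i\cot\frac{3(\omega-\theta)}4\,d\omega .$$
The contour $\mathcal C$ runs from $-\pi+i\infty$ down to $-\pi+i\eta$, across to $\pi+i\eta$, and up to $\pi+i\infty$. The integral does not depend on the small number $\eta>0$.

On the vertical rays, $K$ decays faster than exponentially. Two integrations by parts therefore show that $p$ is a smooth, $\alpha$-periodic solution of the heat equation on $\{r>0\}$. Letting $\eta\to0$ gives, for $\theta\not\equiv\pm\pi$ modulo $\alpha$,
$$p=\sum_{\substack{\theta'\equiv\theta\\|\theta'|<\pi}}K(\theta')-\frac1\alpha\sum_\pm\int_0^\infty\frac{K(\pi+is)\,\sin\phi_\pm}{\cosh\frac{3s}2-\cos\phi_\pm}\,ds,\qquad\phi_\pm=\tfrac32(\pi\pm\theta). \tag{16}$$

The kernels multiplying $K(\pi+is)$ have $L^1(ds)$ norm at most $2\pi/3$. Take $|\theta|\le2\pi/3$. Then all terms of (16) other than $K(\theta)$ have $d\ge1$. Consequently $|p|\le Ch_t(\frac12)$ outside $B(o,\frac12)$, and $|p-K(\theta)|\le Ch_t(1)$ inside that ball.

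**Step 3: $p$ violates the inequality.** Work at $z=0$, $\theta=2\pi/3$. For large $t$, choose $r$ so that $d(2\pi/3)=d_0$. Then $r=d_0+O(1)$. Write $\hat d_s=d(\pi+is)$. Along $\theta=2\pi/3$, formula (16) reads
$$p=2K(2\pi/3)-\frac3{2\pi}\int_0^\infty\frac{K(\pi+is)}{\cosh(3s/2)}\,ds . \tag{17}$$

Consider the linear functional
$$\ell(u)=\partial_tu+(\gamma+\beta a_0^2)u+2\beta a_0\,\partial_ru,$$
evaluated at this point. If $u>0$ satisfies $\beta|\nabla\log u|^2-\partial_t\log u\le\gamma$ there, then $\ell(u)\ge\beta u\,(\partial_r\log u+a_0)^2\ge0$. We show that $\ell(p)<0$.

Each term of (17) has the form $h_t(d)$, where $\cosh d=\cosh r\cosh1+\lambda\sinh r\sinh1$ and $\lambda=\frac12$ or $\lambda=\cosh s$. Differentiation gives
$$\sinh^2d\,\big(1-(\partial_rd)^2\big)=(1-\lambda^2)\sinh^21 .$$
Since $\sinh d\ge\lambda\sinh r\sinh1$, it follows that $|1-\partial_rd|\le3/\sinh^2r$. Also,
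$$\frac{\ell(h_t(d))}{h_t(d)}=(b+\gamma-\beta a^2)+\beta(a-a_0)^2+2\beta a_0a\,(1-\partial_rd).$$
The first two terms on the right vanish at $d=d_0$. Their sum is always at least $\beta(d-d_0)^2/4t^2$.

Below, $c,C>0$ depend only on $\beta$. For large $t$ we have
$$c\le\hat d_s-d_0\le C+s,\qquad a_0\le a(\hat d_s)\le C(1+s),\qquad h_t(\hat d_s)\le h_t(d_0).$$
Moreover $h_t(\hat d_s)\ge c\,h_t(d_0)$ for $s\le1$. Inserting these bounds in (17) gives
$$\ell(p)\le h_t(d_0)\big(Ce^{-2r}-c\,t^{-2}\big).$$
By (15), $r$ grows linearly in $t$. So $\ell(p)<0$ for all sufficiently large $t$. Fix such a $t$.

**Step 4: smoothing.** Write $\sinh^2r\,d\theta^2=(\frac23\sinh r)^2d\vartheta^2$ with $\vartheta\in\mathbb R/2\pi\mathbb Z$. For small $\varepsilon>0$, consider
$$F(r)=\min\big\{\sinh(r-\varepsilon/10),\ \tfrac23\sinh r\big\},\qquad r\ge\varepsilon/10 .$$
The quotient $F/\cosh r$ is a concave, piecewise linear function of $\tanh r$, with its corner in $r<\varepsilon$. Round off the corner, keeping concavity. This concavity is equivalent to $F''\le F$.

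Thus $dr^2+F^2d\vartheta^2$ is a smooth complete plane of curvature at least $-1$. Hence
$$M_\varepsilon=\big(\mathbb R^3,\ dz^2+\cosh^2z\,(dr^2+F^2d\vartheta^2)\big)$$
is complete and has sectional curvature at least $-1$. It agrees with the cone on $\{r\ge\varepsilon\}$.

Let $p^\varepsilon$ be the heat kernel of $M_\varepsilon$ with pole $o$. By the Gaussian upper bound of [LY] and volume comparison, $p^\varepsilon$ is bounded outside $B(o,\frac12)$ up to time $t+1$, uniformly in $\varepsilon$. By Step 2, $p^\varepsilon-p$ is then a bounded solution on $\{r>\varepsilon\}$ with zero initial values and uniformly bounded boundary values.

The function $\psi(r)=-\log\tanh(r/2)$ is positive and harmonic on the cone. The maximum principle for bounded solutions gives
$$|p^\varepsilon-p|\le C\,\psi(r)/\psi(\varepsilon).$$
Since $\psi(\varepsilon)\to\infty$, interior estimates give $p^\varepsilon\to p$ in $C^\infty_{\rm loc}$ on $\{r>0\}$ at positive times. Therefore $\ell(p^\varepsilon)<0$ for small $\varepsilon$. ∎
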